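# Integer Multicommodity Flow in Eulerian Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Integer Multicommodity Flow is hard under most structural restrictions, even with few commodities. It is NP-complete for two commodities on planar graphs, and for three commodities on Eulerian instances. The case that combines planarity, the Euler condition and a fixed number of commodities was left open in the 2009 classification of Naves and Sebő. We settle this case for undirected graphs: it can be decided in polynomial time, wherever the terminals lie, and even when capacities and demands are given in binary. More generally, the problem is in XP when parameterised by the number of commodities, the genus, and the number of vertices that violate the Euler condition. None of these three parameters can be dropped unless P = NP.

The algorithm rests on a new integrality theorem for routing on surfaces. Consider simple curves that pairwise cross at most once. If, for some odd $N$, one can route $N$ copies of each curve using every edge exactly $N$ times, then the curves themselves have an edge-disjoint routing.

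## 1 Introduction

In the Integer Multicommodity Flow problem, several commodities share a capacitated network, and each must send an integral flow of prescribed value from its source to its sink. On undirected graphs, the problem is solvable in polynomial time when the *total demand* is bounded [18]. When only the *number of commodities* is bounded, it is NP-complete, already for two commodities [5].

Bodlaender, Mannens, Oostveen, Pandey and van Leeuwen [2] asked which structural parameters make the problem tractable. For width parameters, their answers are mostly negative. With unary capacities, two commodities give an XNLP-complete problem parameterised by pathwidth. With binary capacities, three commodities give an NP-complete problem on undirected graphs of pathwidth 18. They point to planarity as a restriction that deserves study. Planarity does not suffice on its own, since Naves [13] proved NP-completeness for two commodities on planar graphs.

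Most classical positive results assume the *Euler condition*: at every vertex, the incident capacities and demands have an even sum. Under this condition, the problem is polynomial for two commodities [19], and when the graph remains planar after each source is joined to its sink [25]. It is also polynomial on planar graphs when all terminals lie on one face [17], or when each source–sink pair lies on one of two [16] or three [9, 1] specified faces. These theorems do not cover three commodities whose six terminals are placed freely in the plane. Hence the following question:

> *Is Integer Multicommodity Flow solvable in polynomial time on Eulerian planar instances with a fixed number of commodities?*

The question is left open in the tableau of Naves and Sebő [15], and is stated explicitly by Naves [14], for both undirected and directed graphs. Two earlier results come closest. Sebő [24] gave a polynomial algorithm for a fixed number of commodities when the graph together with the demand edges is planar. Naves [14], following [15], gave a pseudo-polynomial algorithm for Eulerian instances on planar *acyclic* digraphs.

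### 1.1 Our Setting and Contributions

We answer the question for undirected graphs. Call a vertex *odd* if the Euler condition fails at it.

**Theorem 1.1.** *Undirected Integer $\ell$-Commodity Flow, on graphs of orientable genus $g$ with $q$ odd vertices, can be decided in time $f(k)\,|x|^{O(k^2)}$. Here $k=\ell+g+q$, the function $f$ is computable, and $|x|$ is the input size with capacities and demands in binary.*

There is no restriction on the treewidth, the demands, or the location of the terminals. Table 1 shows that all three parameters are needed.

| Commodities | Genus | Odd vertices | Complexity |
|---|---|---|---|
| 2 | 0 | unbounded | NP-complete [13] |
| 3 | unbounded | 0 | NP-complete [26] |
| unbounded | 0 | 0 | NP-complete [11] |
| fixed | fixed | fixed | polynomial (Theorem 1.1) |

*Table 1: The undirected problem. The hardness results hold for unary input, and the algorithm accepts binary input.*

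The main step concerns routing with prescribed homotopy. Call a system of curves *plain* if its curves are simple and any two cross at most once. See Section 2 for the formal definitions.

**Theorem 1.2.** *Let $G$ be a graph on a compact orientable surface, with terminals on the boundary. Let $\mathcal C$ be a plain system of curves between terminals, and let $N$ be odd. Suppose there are walks, $N$ homotopic to each curve of $\mathcal C$, that together traverse every edge exactly $N$ times. Then there are walks, one homotopic to each curve of $\mathcal C$, that together traverse every edge at most once.*

This fails for $N=2$: take a 4-cycle in a disc, and two curves joining its opposite vertices. Fractional homotopic routing is well understood through the work of Schrijver. Integral versions are known in special cases, such as planar graphs with one hole [8], but cut and parity conditions do not suffice in general; see the survey [22]. Theorem 1.2 allows any number of holes and any genus.

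We also obtain two consequences. The first needs no parity assumption. The second strengthens the result of [14] from pseudo-polynomial to polynomial time.

**Corollary 1.3.** *For fixed $\ell$ and $g$, the existence of a half-integral $\ell$-commodity flow meeting given integer demands in an undirected network of genus $g$ can be decided in polynomial time.*

**Corollary 1.4.** *For fixed $\ell$ and $g$, Integer $\ell$-Commodity Flow with binary capacities can be decided in polynomial time for Eulerian instances on acyclic digraphs of genus $g$.*

Several of our tools come from earlier work. The enumeration of homotopy classes follows Schrijver [23]. Uncrossed solutions are used in [13, 14, 15], and integer programming in fixed dimension in [24]. The *positions* of Section 3 are the vertices of Sageev's cube complex [20], and we compare them using the distance familiar from tight spans [4]. Combining a relative interior point of a linear program with an integer point of its affine hull is an idea from promise constraint satisfaction [3]. The new part is the rounding and repair argument that proves Theorem 1.2.

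## 2 Preliminaries

### 2.1 Multicommodity Flow Problems

Graphs are undirected unless stated otherwise, and may have parallel edges. An integer flow decomposes into paths and cycles, so we can state the problem in terms of walks. The *load* of an edge is the total number of times that it is traversed.

> **Undirected Integer $\ell$-Commodity Flow**
>
> **Input:** A graph $G$, positive integer edge capacities $c$, terminals $s_i\ne t_i$ and positive integer demands $d_i$ for $i=1,\dots,\ell$.
>
> **Question:** Is there a family of walks, $d_i$ from $s_i$ to $t_i$ for each $i$, such that every edge $e$ has load at most $c(e)$?

### 2.2 Parameters

A vertex $v$ is *odd* if the capacities of its incident edges and the demands of the commodities with a terminal at $v$ have an odd sum. An instance without odd vertices is *Eulerian*. A directed instance is *Eulerian* if, after adding an arc $t_is_i$ of capacity $d_i$ for each $i$, every vertex has equal incoming and outgoing capacity.

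*Genus* always means orientable genus. For fixed genus, an embedding can be found in linear time [12].

### 2.3 Curves on Surfaces

Let $G$ be embedded on a compact connected orientable surface $\Sigma$ with non-empty boundary. We *thicken* $G$, turning vertices into discs and edges into bands. The disc of a terminal meets $\partial\Sigma$ in an interval, and the thickened graph meets $\partial\Sigma$ nowhere else. *Faces* are the components of its complement. The *gate* of an edge is a cross-section of its band, with one end in the face on either side.

A *curve* joins two points in terminal intervals and otherwise avoids $\partial\Sigma$. Systems of curves are finite, in general position, and have distinct ends. A walk between terminals can be drawn as a curve that runs straight through the bands, with all crossings inside vertex discs. Conversely, a curve in the thickened graph determines a walk by the gates it crosses. When we compare a curve with a walk, homotopies may move the ends within their terminal discs.

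The universal cover $\widetilde\Sigma$ is a closed disc with a closed, nowhere dense part of its boundary circle removed. We orient this circle anticlockwise. We write $\Gamma$ for the group of covering transformations and $\widetilde G$ for the lift of $G$. The group $\Gamma$ is torsion-free and acts freely and properly discontinuously.

We use two standard results.

- A non-simple curve that is homotopic, with ends fixed, to a simple curve has an embedded monogon or bigon (Hass and Scott [7]).
- If two simple curves form no embedded bigon, then any two of their lifts cross at most once, and the curves have the fewest crossings possible in their homotopy classes (the bigon criterion; see [6, Section 1.2]).

**Lemma 2.1.** *Consider a system of curves, each homotopic to a simple curve. By modifications near crossings only, we can obtain a homotopic system of simple curves in which any two lifts cross at most once.*

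*Proof.* Reverse the loop of a monogon, or exchange the two sides of a bigon. This preserves the homotopy classes. It turns one or two crossings into touchings, which we pull apart. When no such step is possible, the two results above apply. ∎

The procedure takes polynomial time, since we can search for monogons and bigons by trying all possible corners.

## 3 Routing from Odd Multiples

In this section, we prove Theorem 1.2. We first introduce *positions*, which describe where a face lies relative to the curves. We then round the $N$-fold routing to a position for each face. The result can be drawn as a routing in which some edges are overloaded, but only in a restricted pattern. Finally, we show that a cheapest drawing of this kind has no overloaded edge.

### 3.1 Positions

A *line* is a lift of a curve of $\mathcal C$. Its ends split the circle into two open intervals, its *sides*. Each side has a *start* and a *finish*, in anticlockwise order. Two lines *cross* if their ends interleave. Every line crosses finitely many others. As $\mathcal C$ is plain, we have:

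> **(P)** If lines $P$ and $Q$ cross and $\gamma\in\Gamma\setminus\{1\}$, then $\gamma P$ and $\gamma Q$ are distinct from $P$ and $Q$ and cross neither of them.

Indeed, lifts of one simple curve are disjoint. A crossing between $\gamma P$ and $Q$, or between $P$ and $\gamma Q$, would give a second crossing of the two underlying curves.

A *gap* is a point of $\partial\widetilde\Sigma$ that is not an end of a line. A gap chooses, for each line, the side that contains it. A *position* $p$ is a choice of one side $p(L)$ for every line $L$, such that any two chosen sides intersect and $p$ differs from the choice of a gap in finitely many lines. We regard gaps as positions.

Let $d(p,p')$ be the number of lines on which $p$ and $p'$ differ. We call $p$ and $p'$ *close* if

$$|d(p,z)-d(p',z)|\le 1\qquad\text{for every gap } z .$$

When $p$ and $p'$ are understood, $X$ denotes the set of lines on which they differ, and

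$$\delta(z)=d(p,z)-d(p',z)=\sum_{L\in X}\bigl(1-2\cdot\mathbf 1_{p(L)}(z)\bigr).$$

**Lemma 3.1.** *Let $p\neq p'$ be close. Then $\delta$ takes only the values $\pm1$, and the starts and finishes of the sides $p(L)$, $L\in X$, alternate around the circle. Moreover, the lines of $X$ pairwise cross.*

*Proof.* The function $\delta$ drops by 2 at each start and rises by 2 at each finish. This gives the first statement.

Any two sides $p(L)$ with $L\in X$ intersect. So do their complements, which are chosen by $p'$. Hence two such sides are nested unless their lines cross. Suppose that some are nested, and take an inclusion-minimal one, $T$, that lies inside another. Add the values of $\delta$ just inside the two ends of $T$. A line crossing that of $T$ contributes 0. Each side containing $T$, including $T$ itself, contributes $-2$. The sum is at most $-4$, a contradiction. ∎

In particular, for $L\in X$, we have $\delta=-1$ just inside either end of $p(L)$, and $\delta=1$ just outside. We also use the following observation.

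> **(E)** Let $T$ be a side chosen by $p$ or by $p'$. Every line of $X$, other than the line of $T$, has an end in $T$.

If the line of $T$ is in $X$, this follows from Lemma 3.1. Otherwise both positions choose $T$, so $T$ meets both sides of every line of $X$.

Next, we define an operation on positions. Let $A$ be a side, or the circle with one gap removed. A position $p$ chooses finitely many sides contained in $A$. If there is at least one, let $\tau_A(p)$ be obtained by *switching* the one that starts last in $A$, that is, replacing it by its complement. The switched side contains no other chosen side, so $\tau_A(p)$ is a position. The mirror operation $\tau'_A$ switches the side that finishes first.

**Lemma 3.2.** *Where they are defined, $\tau_A$ and $\tau'_A$ do not increase $d$, and they map close positions to close positions.*

*Proof.* By symmetry, consider $\tau_A$. Suppose it switches $T=(s,t)$ in $p$ and $T'=(s',t')$ in $p'$. If $T=T'$, then $X$ and $\delta$ do not change. Otherwise, we may assume $s'<s$ in the order along $A$. Then $p'$ does not choose $T$. The line of $T$ leaves $X$ and at most one line enters, so $d$ does not increase.

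Now let $p$ and $p'$ be close. The sides $T$ and $T'$ intersect, because either $p$ chooses both, or both lines are in $X$. So $s'<s<t'$. Every further line $R\in X$ has exactly one end in $T$ and, by (E), an end in $T'$.

If $R$ has an end in $(s',s)$, then it has a side inside $A$ that starts there. This side starts after $T'$, so it is chosen by $p$ and not by $p'$. Hence all ends of lines of $X$ in $(s',s]$ are starts of sides chosen by $p$. By alternation, $s$ is the only one.

Suppose that $R$ has an end strictly between $t$ and $t'$. If $t<t'$, its other end is in $T$. Then $R$ has a side inside $A$ that starts after $s$, which neither position can choose. If $t'<t$, its other end is in $(s',s)$, which we have excluded.

It follows that $\delta=-1$ on $T\setminus T'$ and $\delta=1$ on $T'\setminus T$. The switches replace $\delta$ by $\delta+2(\mathbf 1_T-\mathbf 1_{T'})$, which again has values $\pm1$. ∎

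### 3.2 Rounding

A *labelling* assigns positions to the faces of $\widetilde G$, equivariantly under $\Gamma$. We require that a face containing a gap $z$ has label $z$, and that the labels at the two ends of every gate are close. The next lemma is the only place in this section where we use that $N$ is odd.

**Lemma 3.3.** *Under the hypothesis of Theorem 1.2, a labelling exists.*

*Proof.* Replace each curve of $\mathcal C$ by $N$ parallel copies, with ends in tiny intervals around the original ends. It suffices to consider gaps outside these intervals. Draw the given walks with the ends of these copies, and apply Lemma 2.1. Every gate is still crossed exactly $N$ times. Each line now has $N$ disjoint *copies* in the thickened $\widetilde G$, and copies of non-crossing lines are disjoint. Let $n(F,z)$ be the number of copies that separate the face $F$ from the gap $z$.

For an integer $n$, let $\rho(n)$ be the unique integer with

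$$\rho(n)\equiv n \pmod 2\qquad\text{and}\qquad|\rho(n)-n/N|<1 .$$

It exists because $N$ is odd: if $n/N$ is an integer, then it has the parity of $n$. We have $\rho(n+N)=\rho(n)+1$ and $\rho(-n)=-\rho(n)$. Moreover,

$$|\rho(n)-\rho(n')|=1\quad\text{if $n-n'$ is odd and } |n-n'|\le N, \tag{1}$$

since the left-hand side is odd and less than 3.

We claim that each face $F$ has a position $p_F$ with $d(p_F,z)=\rho(n(F,z))$ for all $z$. Call a side of a line *visible* if $F$ lies on that side of at least one copy. Visible sides of distinct lines intersect, so every choice of visible sides is a position. For the same reason, the lines $L_1,\dots,L_j$ with two visible sides pairwise cross.

For every other line, choose its only visible side. If this side misses $z$, it contributes 1 to $d(p_F,z)$ and $N$ to $n(F,z)$. Otherwise it contributes 0 to both. This proves the claim if $j=0$.

If $j>0$, let $u(z)$ count the copies of $L_1,\dots,L_j$ that separate $F$ from $z$. It is constant on each of the $2j$ intervals between the ends of these lines. Its values on opposite intervals sum to $jN$, so those of $\rho(u)$ sum to $j$. At an end of $L_i$, the contribution of $L_i$ changes from some $t$ to $N-t$. By (1), $\rho(u)$ jumps there by $\pm1$, and it makes the opposite jump at the other end. Choose the side of $L_i$ that starts where the jump is $-1$.

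The number of these $j$ sides that miss $z$ has the same jumps as $\rho(u(z))$, and also sums to $j$ on opposite intervals. Hence the two functions are equal, and the claim follows.

The construction is equivariant, and $p_F=z$ if $F$ contains $z$. If $F$ and $F'$ are joined by a gate, then $n(F,z)-n(F',z)$ is odd and at most $N$ in absolute value. By (1), $p_F$ and $p_{F'}$ are close. ∎

### 3.3 Sketches

A *sketch* is a $\Gamma$-invariant graph $D$, embedded in the thickened $\widetilde G$, finite modulo $\Gamma$, and transversal to the gates. It has a vertex of degree 1 at each end of a line. Its other vertices have degree 4, and closed curves without vertices are allowed. The *regions* of $\widetilde\Sigma\setminus D$ are labelled equivariantly by positions, such that:

- **(S1)** a region containing a gap $z$ has label $z$;
- **(S2)** the labels on the two sides of an edge of $D$ differ in exactly one line;
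- **(S3)** the labels at the two ends of a gate are close.

**Lemma 3.4.** *Every labelling extends to a sketch that crosses each gate exactly $d(p,p')$ times, where $p$ and $p'$ are the labels at its ends.*

*Proof.* We treat one band or disc from each orbit, and translate. In a band, draw one parallel strand for each line of $X$. The labels between the strands are positions, because the lines of $X$ pairwise cross.

Around a vertex disc, we now read a cyclic sequence of positions, with consecutive ones at distance at most 1. Fix a gap $z$, let $A$ be the circle without $z$, and put $\tau_A(z)=z$. Repeated application of $\tau_A$ shrinks the sequence to the constant sequence $z$. Arrange the successive sequences in concentric rings of cells. By Lemma 3.2, adjacent cells have labels at distance at most 1. Erase the borders between equal labels. By parity, all interior vertices now have degree 0, 2 or 4, and we suppress those of degree below 4. ∎

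The *cost* of a sketch is a triple, counted modulo $\Gamma$: the number of gate crossings, the number of vertices of degree 4, and the number of closed curves without vertices. A sketch is *minimal* if its cost is lexicographically smallest. A minimal sketch has two properties.

- **(M1)** Along a gate, no line changes side twice. Otherwise, we apply Lemma 3.4 to the labels of the faces.
- **(M2)** Opposite regions at a vertex have distinct labels. Otherwise, we split the vertex so as to join the two regions.

The *trace* of a line is the union of the edges of $D$ across which that line changes side. It is compact, because $\Gamma$ acts freely on lines. By (M2), each vertex of degree 4 is a crossing of two distinct traces. All four combinations of their sides occur there, so the two lines cross. Thus a trace consists of a simple path between the ends of its line, and possibly some disjoint closed components. Traces of non-crossing lines are disjoint.

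For a side $A$, let $H(A)$ be the open set, bounded by the trace, on which the labels choose $A$.

A *quadrant* is a pair of sides $A=(a,a')$ and $B=(b,b')$ of crossing lines $P$ and $Q$, with ends in the cyclic order $a,b,a',b'$. Its *interval* is $J=A\cap B=(b,a')$, and its *opposite interval* is $I=(b',a)$. An *inner line* of the quadrant has one end in $J$ and one in $I$.

One component of $H(A)\cap H(B)$ is adjacent to $J$. The other components are called *lenses*. A *corner* of a lens is a crossing of the traces of $P$ and $Q$ on its boundary. A lens is *blocked* if some gate with an end in the lens is crossed by the trace of an inner line.

**Lemma 3.5.** *In a minimal sketch, a lens that is not blocked has no corner, and contains no end of a gate crossed by the traces of both $P$ and $Q$.*

*Proof.* Let $U$ be the lens. We first separate it from its translates. Let $\widehat U$ be the closure of $U$ with its holes filled in. Its boundary is connected and lies in the traces of $P$ and $Q$. For $\gamma\ne1$, property (P) shows that $\widehat U$ and $\gamma\widehat U$ have disjoint boundaries. They are not nested, since $\gamma$ has infinite order and the action is properly discontinuous. Hence they are disjoint. No gate joins $U$ to $\gamma U$ either, since it would be crossed by the traces of two non-crossing lines, contrary to (M1) and Lemma 3.1.

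Replace each label $p$ in $U$ by

$$\Psi(p)=\tau_B(\tau'_A(p)),$$

and make the corresponding change in all translates of $U$. We show that the result is a sketch.

Condition (S1) is unaffected. By Lemma 3.2, (S3) holds for gates with both ends in $U$. Labels across an edge inside $U$ remain at distance at most 1, and at distance exactly 1 by parity.

It remains to consider a gate, or a pair of adjacent regions, with a label $p$ in $U$ and a label $p'$ outside $U$. Then $X$ contains $P$ or $Q$.

Suppose $P\in X$. No side chosen by $p$ is properly contained in $A$, since it would contain an end of $P$ by (E). So $\Psi$ switches $A$, together with the side $C=(c,c')\subseteq B$ that starts last among those chosen by $p$. As $C$ contains an end of $P$, we have $b\le c<a'<c'\le b'$. For adjacent regions, $X=\{P\}$ is replaced by the line of $C$, which proves (S2).

For a gate, $\delta$ is replaced by $\delta+2(\mathbf 1_A+\mathbf 1_C-1)$. It rises by 2 on $(c,a')$ and drops by 2 on $(c',a)$. Before the change, $\delta=-1$ just before $a'$, and $\delta=1$ just before $a$. So it suffices to show that no line of $X$ has an end in either interval.

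A line of $X$ with an end in $(c',a)$ has its other end in $A\cap C=(c,a')$, by (E). Suppose that there are ends in $(c,a')$, and let $r$ be the last one. By alternation, $r$ starts a side $(r,r')$ chosen by $p$, and $r'\notin A$. If $r'\in I$, then $U$ is blocked. Otherwise, $(r,r')$ lies in $B$ and starts after $C$. Both are impossible, so (S3) holds.

If $Q\in X$, then $\Psi$ switches $B$, together with the chosen side inside $A$ that finishes first. This case is the mirror image of the previous one.

We have obtained a sketch with the same graph $D$, so it is also minimal. If $p$ in $U$ and some label $p'$ differ in both $P$ and $Q$, at a corner or along a gate, then $\Psi$ switches exactly $A$ and $B$ in $p$. At a corner, this makes two opposite labels equal, contradicting (M2). At a gate, it decreases the distance between the end labels, contradicting (M1). ∎

### 3.4 Minimal Sketches Are Routings

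*Proof of Theorem 1.2.* By Lemmas 3.3 and 3.4, a sketch exists. Take a minimal one. We show that its traces form the required routing.

**Claim 3.6.** *No trace has a closed component.*

*Proof.* Otherwise, choose a closed component whose open disc $U$ contains no closed component of any trace. Let $P$ be its line, and let $A=(a,a')$ be the side chosen in $U$. Call another line a *candidate* if its trace crosses $\partial U$, or crosses a gate that $\partial U$ crosses. All candidates cross $P$. Every trace that meets $U$ crosses $\partial U$. Hence every line other than $P$ whose trace crosses a gate with an end in $U$ is a candidate.

If there is no candidate, erase $\partial U$ and its translates, extending the outside labels inwards. This gives a cheaper sketch.

Otherwise, let $Q$ be the candidate whose end $b$ in $A$ comes last, and let $B$ be its side starting at $b$. No inner line of $(A,B)$ is a candidate, so no lens of $(A,B)$ inside $U$ is blocked.

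If the trace of $Q$ crosses $\partial U$, one of these lenses has a corner. If not, it avoids $U$ and shares a gate with $\partial U$. The ends $b$ and $a'$ are consecutive among those of the lines at this gate. By alternation, the end of the gate in $U$ chooses $B$. Thus $U$ is a lens that contains an end of a gate crossed by both traces. In both cases, we contradict Lemma 3.5. ◁

Each $H(A)$ is now a disc. Every lens has a corner, and is therefore blocked.

Let $(A,B)$ be a quadrant and $u\in H(A)\cap H(B)$. A *loop at $u$* runs from $u$ to $b$ within $\overline{H(B)}$, follows $J$ to $a'$, and returns to $u$ within $\overline{H(A)}$. If $v$ is outside both closed discs, the winding number around $v$ is the same for all loops at $u$. We call $u$ *inverted* for $(A,B)$ if this number is negative for some such $v$.

Whether $u$ is inverted depends only on its component of $H(A)\cap H(B)$. In the component adjacent to $J$, a loop can go to $J$ and return along the same path. So inverted points lie in lenses.

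To compare quadrants at a gate, contract the gate to a point $o$. By (M1), the traces of the lines in its set $X$ remain simple, and $o$ splits each of them into two *legs*. Suppose that an end of the gate lies in $H(A)\cap H(B)$. We call a loop at $o$ *standard* if it goes out along a leg of $Q$ when $Q\in X$, and returns along a leg of $P$ when $P\in X$. Below, points $v$ are taken off all traces.

**Claim 3.7.** *Suppose that this end of the gate is not inverted. Let $v$ be outside $H(A)$ if $P\notin X$, and outside $H(B)$ if $Q\notin X$. Then a standard loop has non-negative winding number around $v$.*

*Proof.* If $v$ is outside both discs, this holds by definition. Otherwise, we move $v$ out of the discs one at a time.

If $v$ is in both discs, move it until it first leaves one, avoiding the common points of the two traces. If $v$ is in exactly one, move it towards $I$ within the complement of the other, until it leaves. This is possible because that complement is connected.

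Whenever $v$ is in one of the discs, the corresponding part of the loop lies on the trace and has the disc on its left. So leaving the disc either preserves the winding number or decreases it by 1. The final value is non-negative, and hence so is the initial one. ◁

**Claim 3.8.** *No quadrant has an inverted point.*

*Proof.* Take a counterexample $(A,B)$ with the fewest inner lines. The lens of an inverted point is blocked. Consider a blocking gate. Its end in the lens is inverted; let $v$ be a point that witnesses this.

Let $R_1,\dots,R_j$, with $j\ge1$, be the inner lines in $X$, in the order of their ends along $J$. Put $R_0=Q$ and $R_{j+1}=P$. These ends cut $J$ into intervals $J_0,\dots,J_j$. The lines $R_i$ and $R_{i+1}$ cross, and their sides containing $J_i$ form a quadrant with interval $J_i$. Its opposite interval lies in $I$, and it has fewer inner lines than $(A,B)$. So it has no inverted point.

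We check that some end of the gate chooses both sides of this quadrant. If one of the two lines is not in $X$, then it is $P$ or $Q$, and both ends choose its side $A$ or $B$. One of them also chooses the required side of the other line. If both lines are in $X$, then the ends of $J_i$ are consecutive among the ends of $X$. Indeed, a line of $X$ with an end in $J_i$ would cross both, and so would be an inner line of $(A,B)$. Alternation now gives the required end of the gate.

Take a standard loop for each of these $j+1$ quadrants. The legs of $R_1,\dots,R_j$ cancel in their sum, which is therefore a loop for $(A,B)$. As $v$ is outside $H(A)$ and $H(B)$, Claim 3.7 applies to every summand. So the winding number around $v$ is non-negative, a contradiction. ◁

**Claim 3.9.** *Every gate is crossed at most once.*

*Proof.* Suppose that $|X|=j\ge2$ at some gate. The ends of the lines of $X$ cut the circle into $2j$ intervals. By Lemma 3.1, each is the interval of a quadrant whose sides are both chosen at one end of the gate. By Claims 3.7 and 3.8, the $2j$ standard loops have non-negative winding numbers everywhere. Their sum is the boundary circle, so these numbers add up to 1.

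Number the legs in the cyclic order of their ends on the circle. The $i$th loop leaves $o$ along leg $i$ and returns along leg $i+1$. Near $o$, its winding number is thus at least 1 on the anticlockwise sector from leg $i$ to leg $i+1$. These sectors cannot overlap. Hence the legs leave $o$ in the same cyclic order as their ends.

Let $p$ be the label at one end of the gate. A leg towards the start of $p(L)$ has that end of the gate on its left. So all legs towards starts leave the gate in one direction along the band, and all legs towards finishes leave in the other. Around $o$, they form two consecutive blocks of $j$ legs. On the circle, starts and finishes alternate. This is a contradiction. ◁

Each trace is a path with the same ends as its line. Its projection to $\Sigma$ therefore gives a walk homotopic to the corresponding curve of $\mathcal C$. By Claim 3.9, these walks traverse every edge at most once. ∎

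## 4 Algorithms

We now turn Theorem 1.2 into an algorithm. We first enumerate the homotopy classes that a solution may use. For each choice, we set up a linear program. By Theorem 1.2, only the few variables that count the walks in each class must be integral. For all other variables, odd denominators suffice.

### 4.1 Enumerating Homotopy Classes

We start with some simplifications. In any solution, the unused capacity forms a multigraph whose vertices of odd degree are exactly the $q$ odd vertices. It therefore contains $q/2$ edge-disjoint paths that pair them up. We try all pairings, adding a commodity of demand 1 for each pair. The resulting instances are Eulerian, and one of them is feasible if and only if the original instance is.

From now on, the instance is Eulerian and $\ell$ includes the added commodities. We treat components separately, so assume that $G$ is connected and $\ell\ge1$. We move each terminal of commodity $i$ to a new pendant vertex, attached by an edge of capacity $d_i$. All terminals are now distinct.

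Take a cellular embedding of genus at most $g$, and obtain $\Sigma$ by cutting a small hole next to each terminal. Put $h=g+\ell$ and $m=|E(G)|$. We may assume $h\le m$. A solution is *even* if every edge has even unused capacity.

**Lemma 4.1.** *A feasible instance has an even solution that can be drawn as a plain system, such that curves of the same commodity are disjoint and each walk traverses each edge at most twice. In it, each commodity uses $O(h)$ homotopy classes.*

*Proof.* The unused capacity of a solution decomposes into closed walks. As $G$ is connected, these can be spliced into the solution one at a time. So an even solution exists. Choose an even solution and a drawing with minimum total length and, subject to this, with the fewest crossings.

If a walk $W_1eW_2eW_3$ traverses $e$ twice in the same direction, we can replace it by the shorter walk $W_1W_2^{-1}W_3$. So each walk traverses each edge at most twice.

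If a curve crosses itself, we can reverse the loop. If two curves cross twice, we can exchange their parts between the two crossings. If two curves of the same commodity cross, we can exchange their final parts. Each operation preserves all loads and removes a crossing, so none applies.

Finally, take one curve from each homotopy class of a commodity. These form an embedded graph on two vertices, in which every disc face of length two contains a hole. By Euler's formula, it has $O(h)$ edges. ∎

Fix a lift $\tilde s_i$ of each source. Call a curve *short* if it is a drawing of a walk that traverses each edge at most twice.

**Lemma 4.2.** *For each commodity $i$, we can compute in time $m^{O(h)}$:*

1. *a list of systems of disjoint simple $s_i$–$t_i$ curves that contains, up to homotopy, every such system of $O(h)$ short curves;*
2. *a set $E_i$ of edges of $\widetilde G$ that contains all edges used by the lift from $\tilde s_i$ of any short simple curve starting at $s_i$.*

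*Proof.* Cut $\Sigma$ into a polygon along $O(h)$ disjoint cuts that avoid the vertex discs. By following a spanning tree of the dual graph, we ensure that each cut crosses $O(m)$ bands. We count the terminal intervals as sides of the polygon.

A system as in the first statement becomes a set of $m^{O(1)}$ disjoint chords. If some chord returns to the same side, push an innermost such chord across the cut. When none is left, the system is determined up to homotopy by the number of chords between each pair of sides. As the chords are disjoint, only $O(h)$ of these numbers are non-zero. We enumerate the $m^{O(h)}$ possibilities and keep those that glue to a system of $O(h)$ curves from $s_i$ to $t_i$.

For the second statement, consider each edge $e$ in turn. An initial part of a short simple curve that ends on the gate of $e$ can be made to end at the midpoint of that gate. Add one cut that ends at this midpoint, and treat its tip as a side of length zero. The same enumeration lists the homotopy classes of all these initial parts. Each class determines a lift of $e$, which we put in $E_i$.

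Lifts of vertices and edges are represented by reduced words in the original cuts. Hence equality and incidence can be tested in polynomial time. ∎

### 4.2 Points with Odd Denominators

We use two algorithmic results. The affine hull of a rational polytope, and the affine lattice of integer points in that hull, can be computed in polynomial time [21]. A mixed integer program with $r$ integer variables and size $S$ can be solved in time $f(r)S^{O(1)}$ [10].

**Lemma 4.3.** *There is an algorithm that takes a rational polytope $\Pi\subseteq\mathbb R^r\times\mathbb R^s$, given by a system of size $S$, runs in time $f(r)S^{O(1)}$, and has the following properties.*

1. *If $\Pi$ contains an integer point, it accepts.*
2. *If it accepts, then $\Pi$ contains a point $(w,y)$ such that $w$ is integral and $Ny$ is integral for some odd $N$.*

*Proof.* Compute the set $Z$ of integer points in the affine hull of $\Pi$, and reject if it is empty. Let $\Pi'$ and $\Lambda$ be the projections of $\Pi$ and $Z$ to $\mathbb R^r$. Then $\Lambda$ is an affine lattice that spans the affine hull of $\Pi'$. Let $t$ be its dimension.

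Partition $\Lambda$ into the $(t+1)^t$ cosets of $(t+1)(\Lambda-\Lambda)$. For each coset $K$, compute a maximal affinely independent subset of $K\cap\Pi'$. This takes $O(r^2)$ mixed integer programs with $O(r)$ integer variables, each asking for a point that violates an integral equation of the current affine hull by at least 1.

If some subset has $t+1$ points, accept. Otherwise, recurse for each non-empty subset, on the part of $\Pi$ where $w$ lies in the affine hull of that subset. Accept if some recursive call accepts.

The dimension $t$ decreases in each call. The added equations are defined by integer points of the original $\Pi'$, so their size remains polynomial. This gives the running time. An integer point of $\Pi$ projects into some $K\cap\Pi'$, so either we accept or it survives in a recursive call. This proves the first property.

Suppose that we find $t+1$ affinely independent points in one coset. Their barycentre $w$ lies in $\Lambda$ and in the relative interior of $\Pi'$. Hence there is an integer point $(w,a)\in Z$, and a rational point $(w,b)$ in the relative interior of $\Pi$. Let $M$ be a large even integer such that $Mb$ is integral. Then

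$$\Bigl(w,\ \frac{a+Mb}{M+1}\Bigr)\in\Pi,$$

which proves the second property with $N=M+1$. ∎

### 4.3 Parameterisation by Commodities, Genus and Odd Vertices

*Proof of Theorem 1.1.* We try all $m^{O(\ell h)}$ ways to choose one system per commodity from the lists of Lemma 4.2. We superimpose the chosen systems and apply Lemma 2.1. If the result is not plain, we discard the choice. Otherwise, let $C_1,\dots,C_r$ be its curves, where $r=O(\ell h)$.

We define a polytope $\Pi$ with non-negative variables $w_j$, $y_j$ and $\sigma_e$. For a curve $C_j$ of commodity $i$, the vector $y_j$ has one entry for each orientation of each edge in $E_i$. The constraints are as follows.

- The vector $y_j$ is a flow of value $w_j$ from $\tilde s_i$ to the other end of the lift of $C_j$ that starts at $\tilde s_i$.
- For each commodity $i$, the values $w_j$ of its curves sum to $d_i$.
- For each edge $e$ of $G$,
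$$2\sigma_e+\sum_{j=1}^r\ \sum_{\alpha\text{ an oriented lift of }e} y_j(\alpha)=c(e).$$

We run the algorithm of Lemma 4.3, with $w_1,\dots,w_r$ as the first $r$ coordinates. We answer yes if it accepts for some choice.

**Claim 4.4.** *If the instance is feasible, we answer yes.*

*Proof.* Take the solution of Lemma 4.1, and select one curve from each homotopy class. These curves form a plain system. Up to homotopy, it is among our choices. It is not discarded, because Lemma 2.1 minimises the crossings of every pair of curves.

Let $w_j$ count the walks in class $j$, let $y_j$ be the sum of their lifts, and let $\sigma_e$ be half the unused capacity of $e$. By Lemma 4.2, the lifts use only edges of the sets $E_i$. So this is an integer point of $\Pi$. ◁

**Claim 4.5.** *If we answer yes, the instance is feasible.*

*Proof.* We have a point of $\Pi$ such that $w$, $Ny$ and $N\sigma$ are integral for some odd $N$. Decompose each flow $Ny_j$ into paths and cycles, and project them to $G$. This gives $Nw_j$ walks homotopic to $C_j$, and some contractible closed walks. For each edge $e$, add $N\sigma_e$ closed walks that traverse $e$ and return at once. Every edge $e$ now has load exactly $Nc(e)$.

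As $G$ is connected and all capacities are positive, we can splice the closed walks into the other walks one at a time. They are contractible, so no homotopy class changes.

Replace each edge $e$ by $c(e)$ parallel edges, and assign $N$ traversals to each. Replace each $C_j$ by $w_j$ parallel copies, which again gives a plain system. Theorem 1.2 yields $w_j$ walks homotopic to $C_j$, for each $j$, that together use every parallel edge at most once. These walks meet the demands within the capacities. ◁

The expanded graph in Claim 4.5 is used only in the proof, and the algorithm never builds it. Each polytope has size $m^{O(h)}|x|^{O(1)}$. Including the pairings of the odd vertices, the total running time is $f(k)|x|^{O(k^2)}$. ∎

*Proof of Corollary 1.3.* Double all capacities and demands. The resulting instance is Eulerian, and Theorem 1.1 applies. ∎

*Proof of Corollary 1.4.* We use the known reduction to the undirected case (cf. [26]). Fix a topological order, and answer no if some $t_i$ precedes $s_i$. Otherwise, by the Euler condition, the capacity leaving each initial segment of the order equals the demand that this segment separates.

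In a solution of the underlying undirected instance, each such cut is therefore filled by walks that cross it once, in the forward direction. Every arc lies in one of these cuts, so the solution respects all directions. The undirected instance is Eulerian, and Theorem 1.1 applies. ∎

## 5 Conclusions

With a fixed number of commodities, neither planarity nor the Euler condition makes undirected Integer Multicommodity Flow tractable, but the two together do. The result extends to bounded genus and a bounded number of odd vertices. It rests on the fact that, once a plain system of homotopy classes is fixed, odd denominators are no obstacle to integrality.

Several questions remain. First, is the problem fixed-parameter tractable in $\ell$ on Eulerian planar instances? Our exponent depends on $\ell$ only through the enumeration in Lemma 4.2. Second, we treat the decision problem. Our proof of Theorem 1.2 works with unit capacities, and does not directly construct a flow in time polynomial in the binary input.

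Finally, the directed version of the question of Naves and Sebő remains open for digraphs with cycles. The rounding in Section 3 can reverse the direction in which an edge is used, so that case needs a further idea.
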